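\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\TO}{\mathrm{TOP}/\mathrm{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Int}{int}

\begin{document}
\title[Lusin Approximation by Volume Preserving Diffeomorphisms]{Lusin Approximation of Incompressible Bi-Lipschitz Maps by Volume Preserving Diffeomorphisms}
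\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a bi-Lipschitz homeomorphism between bounded open subsets of $\R^n$, $n\neq 4$, with $\det Df=1$. We prove that, outside a set of arbitrarily small measure, $f$ equals a volume preserving $C^1$ diffeomorphism whose local bi-Lipschitz constant depends only on $n$ and that of $f$. The one hypothesis is that $f$ be a locally uniform limit of smooth embeddings, which is automatic if $n\leq 3$ or the domain is contractible. This solves the incompressible Ball--Evans approximation problem for bi-Lipschitz maps in every dimension other than four. We also obtain $C^m$ approximations, and we show by example that the hypothesis cannot be dropped.
\end{abstract}

\maketitle

\section{Introduction}

A Lusin approximation of a map is a more regular map which equals it outside a set of small measure. Every Lipschitz map between Euclidean spaces has Lusin approximations of class $C^1$ with comparable Lipschitz constant, and pointwise differentiability of order $m$ leads to approximations of class $C^m$ \cite{CZ61,LT94,Whi51}. These approximations are assembled with a partition of unity, so they usually lose any nonlinear property of the original map. Here we ask for approximations which keep two such properties, both basic in elasticity and fluid mechanics: invertibility and preservation of volume.

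Invertibility is the subject of the Ball--Evans problem, which asks whether a Sobolev homeomorphism is a limit of diffeomorphisms in the Sobolev norm \cite{Bal01}. In the plane the answer is positive \cite{HP18,IKO11}, and planar bi-Lipschitz maps have approximations with controlled bi-Lipschitz constant \cite{DP14}. Uniform approximation with controlled distortion is known in dimensions two and three \cite{Kii83}. In dimension $n\geq 4$ there are counterexamples in $W^{1,p}$ for $p<\lfloor n/2\rfloor$ \cite{CHT18}. Lusin type theorems for diffeomorphisms, without bounds on the derivative, appear in \cite{GGH,Wh69}.

The version of the Ball--Evans problem in which all maps have Jacobian one was posed by Azevedo and is recorded as Open Problem 5 in \cite{Hen25}. Avila proved that volume preserving $C^1$ diffeomorphisms are $C^1$ limits of smooth ones \cite{Avi10}, and uniform approximation of volume preserving homeomorphisms is understood for $n\neq4$ \cite{Mul14}. For the linearized constraint $\Div u=0$ there is a Lipschitz truncation \cite{BDF12}. One cannot simply take a $C^1$ approximation and repair its Jacobian afterwards, because a positive continuous function need not be the Jacobian of any bi-Lipschitz map \cite{BK98,McM98}.

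Our principal result is Theorem \ref{main}. Let $n\neq 4$ and let $f$ be a locally $L$-bi-Lipschitz homeomorphism between bounded open subsets of $\R^n$. Assume $f$ is smoothable, meaning that it is a locally uniform limit of smooth embeddings (Definition \ref{smoothable}). Then $f$ has Lusin approximations which are $C^1$ diffeomorphisms, are locally $C(n,L)$-bi-Lipschitz, and preserve volume if $f$ does. They can be taken of class $C^m$ if $f$ is $m$ times $L^1$ differentiable almost everywhere. It follows that, for bi-Lipschitz maps, the incompressible Ball--Evans problem has a positive answer exactly when $f$ is smoothable (Corollary \ref{BE}). Smoothability always holds if $n\leq 3$ or the domain is contractible.

The proof has two parts. First we smooth $f$ cube by cube, using only finitely many local models. This way of obtaining uniform constants is due to Carleson \cite{Car74} and Tukia and V\"ais\"al\"a \cite{TV81}; see also \cite{Att94} for related arguments in bounded geometry. For $n\geq5$ a smoothing chosen on one cube may be impossible to continue to the next. We use finiteness of the homotopy groups of $\TO$ to show that a finite list always contains a choice which can be continued. Second, we restore the volume by Moser's method \cite{Mos65}, without moving the set where the two maps agree. This requires the volume defect of a Whitney extension to be the divergence of a small vector field. We verify that condition from $L^1$ differentiability, a technique used in \cite{CPS21} for the area condition on horizontal curves.

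Theorem \ref{example} shows that smoothability is a genuine restriction. For each $n\geq 9$ it gives a volume preserving bi-Lipschitz map between domains of $\R^n$ which is not smoothable. The obstruction is the classical one coming from exotic spheres.

We do not treat dimension four, where the smoothing theory we use is unavailable, or Sobolev homeomorphisms with unbounded derivative. The constant $C(n,L)$ comes from a compactness argument and is not explicit.

The paper is organized as follows. Section \ref{prelim} fixes notation and states the results we quote. Section \ref{facts} develops the smoothing procedure and the volume correction. Theorem \ref{main} is proved in Section \ref{secmain} and Theorem \ref{example} in Section \ref{secexample}.

\section{Preliminaries}\label{prelim}

Throughout, $n\geq2$ and $\Omega,\Omega'\subset\R^n$ are bounded and open. An embedding is a continuous injective map. Smooth means $C^\infty$, and a smooth or $C^1$ embedding is required to have invertible derivative. A property holds \emph{near} $X$ if it holds on a neighborhood of $X$. We write $|E|$ for Lebesgue measure and use the operator norm on matrices.

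\subsection{Bi-Lipschitz Maps and Dyadic Cubes}

\begin{definition}
A homeomorphism $f\colon\Omega\to\Omega'$ is \emph{locally $L$-bi-Lipschitz} if $f$ and $f^{-1}$ are locally Lipschitz with $|Df|\leq L$ and $|D(f^{-1})|\leq L$ almost everywhere.
\end{definition}

Let $x\in\Omega$ and $t=\dist(x,\partial\Omega)$. Applying $f^{-1}$ to a shortest segment from $f(x)$ to $\partial\Omega'$ shows that $B(f(x),t/L)\subset\Omega'$. Hence $f$ is $L$-bi-Lipschitz on $B(x,t/L^2)$.

\begin{definition}\label{smoothable}
A homeomorphism $f\colon\Omega\to\Omega'$ is \emph{smoothable} if, for every open $U\Subset\Omega$, the restriction $f|_U$ is a uniform limit of smooth embeddings $U\to\R^n$.
\end{definition}

Cubes are closed with sides parallel to the axes. A cube $Q$ has center $c_Q$ and side $\ell_Q$, and $\lambda Q$ is the concentric cube of side $\lambda\ell_Q$. We put $Q_0=[-\frac12,\frac12]^n$ and $\Lambda=100\sqrt n L^2$. For a bounded open set $G$ and an integer power $r$ of $2$, define
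\[d_{G,r}(x)=\min\{r,\dist(x,\R^n\setminus G)\}.\]
Let $\cW(G,r)$ consist of the maximal dyadic cubes $Q$ with $\ell_Q\leq r$ and $\Lambda Q\subset G$. These cubes cover $G$, and the cubes $10Q$ form a locally finite family in $G$. We call $Q,Q'\in\cW(G,r)$ \emph{neighbors} if $10Q\cap10Q'\neq\varnothing$.

If $\ell_Q<r$, maximality gives a point outside $G$ within distance $(\Lambda+1)\ell_Q$ of $c_Q$ in the maximum norm. It follows that neighbors satisfy $\ell_{Q'}\leq2\ell_Q$, so each cube has at most $k=k(n)$ neighbors, including itself. It also follows that
\begin{equation}\label{size}
\ell_Q\leq d_{G,r}\leq C(n,L)\ell_Q\quad\text{on }10Q.
\end{equation}
A locally $L$-bi-Lipschitz map on $\Omega$ is $L$-bi-Lipschitz on $10Q$ for every $Q\in\cW(\Omega,r)$.

\subsection{$L^1$ Differentiability and Whitney Extension}

\begin{definition}
A map $f$ is \emph{$m$ times $L^1$ differentiable} at $a$ if there is a polynomial map $T_a$ of degree at most $m$ with $\int_{B(a,t)}|f-T_a|=o(t^{n+m})$ as $t\to0$.
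\end{definition}

By Rademacher's theorem, a locally Lipschitz map has this property almost everywhere for $m=1$.

\begin{lemma}\label{jets}
Let $f\colon\Omega\to\R^n$ be locally Lipschitz and $m$ times $L^1$ differentiable almost everywhere. For $\eps>0$ there are a compact $K_0\subset\Omega$ with $|\Omega\setminus K_0|<\eps$ and $w_0\in C_c^m(\R^n;\R^n)$ such that, uniformly for $a\in K_0$,
\[\sup_{B(a,t)}|f-w_0|=o(t),\qquad\int_{B(a,t)}|f-w_0|=o(t^{n+m}).\]
In particular $w_0=f$ and $Dw_0=Df$ on $K_0$.
\end{lemma}

\begin{proof}
We follow \cite{CZ61}. By the theorems of Rademacher, Lusin and Egorov, we can choose $K_0$ so that $T_a$ depends continuously on $a\in K_0$, and so that both the first order differentiability and the $L^1$ differentiability of order $m$ are uniform on $K_0$. For $a,b\in K_0$ and $t=|a-b|$ we get $\int_{B(a,t)}|T_a-T_b|=o(t^{n+m})$. Equivalence of norms on polynomials gives $|D^j(T_a-T_b)(a)|=o(t^{m-j})$ for $j\leq m$. Whitney's theorem \cite{Whi34} now provides $w_0$ with Taylor polynomial $T_a$ at every $a\in K_0$.
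\end{proof}

The standard estimates for Whitney's extension formula, applied to the jet of $w_0$ on a compact set, give the following.

\begin{theorem}[Whitney \cite{Whi34}]\label{Whitney}
Let $w_0\in C_c^m(\R^n;\R^n)$. There is a nondecreasing function $\omega$ with $\omega(0+)=0$ and the following property. For every nonempty compact $K$ there is $w\in C^m(\R^n;\R^n)$, smooth outside $K$ and with the same $m$-jet as $w_0$ on $K$, such that
\[|D^j(w-w_0)(x)|\leq\omega(t)t^{m-j}\quad(0\leq j\leq m),\qquad|D^{m+1}w(x)|\leq\omega(t)/t\]
whenever $t=\dist(x,K)\in(0,1]$.
\end{theorem}

\subsection{Isotopies and Smooth Structures}

\begin{theorem}[Edwards--Kirby]\label{EK}
Let $U,V\subset\R^n$ be open, $Y\subset U$ compact, $D\subset V$ closed in $\R^n$, and $\eps>0$. There is $\delta>0$ with the following property. If an embedding $h\colon U\to\R^n$ satisfies $|h-\id|\leq\delta$ and $h=\id$ on $U\cap V$, then there is an isotopy $\theta_t$ of $\R^n$, supported in a compact subset of $U\setminus D$, with
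\[\theta_0=\id,\qquad\theta_1=h\text{ on }Y,\qquad|\theta_1-\id|\leq\eps.\]
\end{theorem}

This is \cite[Theorem 5.1]{EK71}. That result deforms $h$, within a compact set and relative to a neighborhood of $D$, through embeddings $h_t$ close to the inclusion to an embedding which is the identity on $Y$. One takes $\theta_t=h\circ h_t^{-1}$, extended by the identity.

Let $M$ be a metrizable topological manifold without boundary and let $X\subset M$ be closed. Suppose the smooth structures $\Sigma_0,\Sigma_1$ on $M$ agree near $X$. A \emph{concordance rel $X$} from $\Sigma_0$ to $\Sigma_1$ is a smooth structure on $M\times\R$ which equals $\Sigma_0\times\R$ near $(M\times(-\infty,0])\cup(X\times\R)$ and equals $\Sigma_1\times\R$ near $M\times[1,\infty)$. Concordance rel $X$ is an equivalence relation.

\begin{theorem}[Kirby--Siebenmann \cite{KS77}]\label{KS}
Assume $\dim M\geq5$.
\begin{enumerate}
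\item Let $\Gamma$ be a concordance rel $X$ from $\Sigma_0$ to $\Sigma_1$. Let $V$ be an open neighborhood of a compact set $Y$, and let $\eps>0$. There are a compact $Z\subset V$, a homeomorphism $\theta$ of $M$ which has support in $Z\setminus X$ and moves points by at most $\eps$, and a concordance rel $X\cup Y$ from $\Sigma_0$ to $\theta^*\Sigma_1$ which equals $\Gamma$ outside $Z\times\R$. In particular $\theta^*\Sigma_1=\Sigma_0$ near $X\cup Y$.
\item Fix $\Sigma_0$. Concordance classes rel $X$ of structures equal to $\Sigma_0$ near $X$ correspond bijectively to homotopy classes of maps $M\to\TO$, where maps and homotopies send a neighborhood of $X$ to the base point. The class of $\Sigma_0$ corresponds to the constant map. The correspondence is compatible with restriction to open subsets and with shrinking $X$.
\item The space $\TO$ is simply connected and all its homotopy groups are finite.
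\item If $\Sigma_0\times\R^q$ and $\Sigma_1\times\R^q$ are concordant, then so are $\Sigma_0$ and $\Sigma_1$.
\end{enumerate}
\end{theorem}

Part (1) is the Concordance Implies Isotopy Theorem \cite[Essay I, Theorem 4.1]{KS77}. The new concordance is the pullback of $\Gamma$ by the homeomorphism of $M\times[0,1]$ given there, made a product near $M\times\{1\}$ by uniqueness of collars. Part (2) is \cite[Essay IV, Theorem 10.1]{KS77}. Part (3) is in \cite[Essay V, \S5]{KS77} and uses \cite{KM63}. Part (4) is the Product Structure Theorem \cite[Essay I, \S5]{KS77}. We apply (2) only to polyhedral pairs $(M,X)$, for which the homotopy classes in question are the usual relative ones.

In low dimensions there is no obstruction to smoothing.

\begin{theorem}[Moise, Munkres \cite{Moi52,Mun60}; see also \cite{Ham76}]\label{MM}
Let $n\leq3$, let $M\subset\R^n$ be open, $X\subset M$ relatively closed, $Y\subset M$ compact, and $\eps>0$. Suppose an embedding $F\colon M\to\R^n$ is a smooth embedding near $X$. Then there is a homeomorphism $\theta$ with compact support in $M\setminus X$ such that $|\theta-\id|\leq\eps$ and $F\circ\theta$ is a smooth embedding near $X\cup Y$.
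\end{theorem}

For an embedding $F$ of an open set $M\subset\R^n$ into $\R^n$, let $\Sigma_F$ be the smooth structure on $M$ having $F$ as a chart.

\begin{definition}
The embedding $F$ is \emph{unobstructed rel $X$} if it is a smooth embedding near $X$ and, in case $n\geq5$, there is a concordance rel $X$ from $\Sigma_{\id}$ to $\Sigma_F$.
\end{definition}

\begin{remark}\label{isotopy}
Let $\theta_t$ be an isotopy of $M$ with $\theta_0=\id$ which fixes a neighborhood of $X$. Then $\Sigma_F$ and $\Sigma_{F\circ\theta_1}$ are concordant rel $X$. Indeed, make the isotopy stationary for $t\leq1/3$ and $t\geq2/3$, and use $(x,t)\mapsto(F(\theta_t(x)),t)$ as a chart.
\end{remark}

\begin{remark}\label{automatic}
Every homeomorphism $\Omega\to\Omega'$ is smoothable if $n\leq3$, by Theorem \ref{MM}. The same holds if $n\geq5$ and $\Omega$ is contractible, by Theorem \ref{KS}(2) and (1).
\end{remark}

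\section{Facts about Smoothing and Volume Correction}\label{facts}

\subsection{Smoothing with Finitely Many Models}

\begin{lemma}\label{start}
Let $n\neq4$, let $f\colon\Omega\to\Omega'$ be smoothable, and let $F=f\circ\theta$ with $\theta$ a homeomorphism of $\Omega$ isotopic to the identity. Let $X\subset\Omega$ be a finite union of pairwise disjoint cubes. If $F$ is a smooth embedding near $X$, then $F$ is unobstructed rel $X$.
\end{lemma}

\begin{proof}
We may assume $n\geq5$. Let $c\colon\Omega\to\TO$ correspond to $\Sigma_f$ in Theorem \ref{KS}(2), with $\Sigma_0=\Sigma_{\id}$. Let $U'\Subset U\Subset\Omega$ be open. If a smooth embedding $e\colon U\to\R^n$ is close enough to $f$, then Theorem \ref{EK} applies to $f^{-1}\circ e$. It gives an isotopy $\theta_t$ of $\Omega$ with $f\circ\theta_1=e$ on $U'$. By Remark \ref{isotopy}, $c$ is nullhomotopic on $U'$.

Exhaust $\Omega$ by finite subcomplexes $P_j$ of a triangulation. The nullhomotopies of $c|_{P_j}$, up to homotopy with fixed ends, form a nonempty set. This set is in bijection with the fundamental group of the space of maps $P_j\to\TO$, so it is finite by Theorem \ref{KS}(3). An inverse limit of nonempty finite sets is nonempty. Hence we can choose the classes compatibly, and the homotopy extension property yields a nullhomotopy of $c$.

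Now let $c'$ correspond to $\Sigma_F$ rel $X$. By Remark \ref{isotopy}, $c'$ is homotopic to $c$ and so to the constant map. On $X$ this homotopy is a loop in the space of maps $X\to\TO$. That space is simply connected, since the components of $X$ are contractible. The homotopy can therefore be made stationary on $X$, and Theorem \ref{KS}(2) gives the concordance.
\end{proof}

The next lemma says that finitely many ways of smoothing a given map on a cube are enough, whatever happens outside the cube.

\begin{lemma}\label{list}
Let $n\neq4$, $W=\Int4Q_0$ and $\eps>0$. Let $X$ be the intersection of $W$ with a finite union of cubes. Let $H\colon W\to\R^n$ be an embedding which is a smooth embedding near $X$. There is a finite set $\Theta$ of homeomorphisms with compact support in $W\setminus X$ such that:
\begin{enumerate}
\item Each $\theta\in\Theta$ satisfies $|\theta-\id|\leq\eps$, and $H\circ\theta$ is a smooth embedding near $X\cup2Q_0$.
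\item If $n\leq3$, then $\Theta\neq\varnothing$.
\item If $n\geq5$ and $\Gamma$ is any concordance rel $X$ from $\Sigma_{\id}$ to $\Sigma_H$, then for some $\theta\in\Theta$ there is a concordance rel $X\cup2Q_0$ from $\Sigma_{\id}$ to $\Sigma_{H\circ\theta}$ which equals $\Gamma$ outside $Z\times\R$, for some compact $Z\subset W$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $n\leq3$ use Theorem \ref{MM}. Let $n\geq5$. If there is no $\Gamma$ as in (3), take $\Theta=\varnothing$. Otherwise regard all such $\Gamma$ as smooth structures on $M=W\times\R$. Any two of them agree near the closed set
\[E=(X\times\R)\cup\big(W\times(\R\setminus(0,1))\big).\]
The pair $(M,E)$ has the homotopy type of a finite polyhedral pair. By Theorem \ref{KS}(2) and (3), these structures fall into finitely many concordance classes rel $E$. Choose representatives $\Gamma_1,\dots,\Gamma_q$.

Apply Theorem \ref{KS}(1) on $W$ to $\Gamma_j$, with $Y=2Q_0$ and $V=\Int3Q_0$. We obtain a compact set $Z_j\subset V$, a homeomorphism $\theta_j$, and a concordance $\Gamma_j'$ rel $X\cup2Q_0$ from $\Sigma_{\id}$ to $\Sigma_{H\circ\theta_j}$. The set $\Theta=\{\theta_1,\dots,\theta_q\}$ satisfies (1).

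Let $\Gamma$ be given, and choose $j$ so that $\Gamma_j$ is concordant to $\Gamma$ rel $E$. Apply Theorem \ref{KS}(1) again, now on $M$ with the compact set $3Q_0\times[0,1]$. This gives a homeomorphism $\Psi$ with compact support in $M\setminus E$ such that $\Psi^*\Gamma=\Gamma_j$ near $3Q_0\times\R$. Use the structure $\Gamma_j'$ on $V\times\R$ and the structure $\Psi^*\Gamma$ on $(W\setminus Z_j)\times\R$. On the overlap both equal $\Gamma_j$, so they define a smooth structure on $M$. Since $\Psi=\id$ near $E$ and $\theta_j=\id$ outside $Z_j$, this structure satisfies (3) with $\theta=\theta_j$.
\end{proof}

Let $f\colon\Omega\to\Omega'$ be locally $L$-bi-Lipschitz. For $Q\in\cW(\Omega,r)$ choose $z_Q\in\Z^n$ with $|f(c_Q)/\ell_Q-z_Q|\leq\sqrt n$. We rescale any map $F\colon\Omega\to\R^n$ by
\[F_Q(x)=F(c_Q+\ell_Qx)/\ell_Q-z_Q,\qquad x\in10Q_0.\]
Each $f_Q$ lies in the set $\mathcal B$ of $L$-bi-Lipschitz maps $b\colon10Q_0\to\R^n$ with $|b(0)|\leq\sqrt n$. This set is compact in the uniform norm. If $Q$ and $Q'$ are neighbors, then wherever both sides are defined,
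\begin{equation}\label{transition}
F_Q=\beta\circ F_{Q'}\circ\alpha,
\end{equation}
where
\[\alpha(x)=\frac{c_Q-c_{Q'}+\ell_Qx}{\ell_{Q'}},\qquad\beta(y)=\frac{\ell_{Q'}}{\ell_Q}(y+z_{Q'})-z_Q.\]
The dilation factors of $\alpha$ and $\beta$ lie in $\{\frac12,1,2\}$. Their translation parts lie in $\frac14\Z^n$ and are bounded in terms of $n$ and $L$; for $\beta$ this is seen by taking $F=f$. Thus $\alpha$ and $\beta$ belong to a finite set depending only on $n$ and $L$.

\begin{proposition}\label{smoothing}
Let $n\neq4$ and $L\geq1$. There is $\delta=\delta(n,L)>0$ such that, for every finite set $\cF_0$ of smooth embeddings $2Q_0\to\R^n$, there is a finite set $\cF$ of smooth embeddings $Q_0\to\R^n$ with the following property.

Let $f\colon\Omega\to\Omega'$ be locally $L$-bi-Lipschitz and $\cW_0\subset\cW=\cW(\Omega,r)$. Suppose a homeomorphism $F_0\colon\Omega\to\Omega'$ satisfies:
\begin{enumerate}
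\item $|F_0-f|\leq\delta\ell_Q$ on each $Q\in\cW$,
\item $(F_0)_Q|_{2Q_0}\in\cF_0$ for each $Q\in\cW_0$,
\item $F_0$ is unobstructed rel $\bigcup_{Q\in\cW_0}2Q$.
\end{enumerate}
Then there is a smooth diffeomorphism $F\colon\Omega\to\Omega'$ which equals $F_0$ on the cubes of $\cW_0$, and satisfies $|F-f|\leq\ell_Q$ on $Q$ and $F_Q|_{Q_0}\in\cF$ for every $Q\in\cW$.
\end{proposition}

\begin{proof}
Give the cubes of $\cW_0$ color $0$. Give the other cubes colors $1,\dots,k$, so that distinct neighbors among them have different colors. Put $\lambda_i=2-i/k$ and
\[X_i=\bigcup_{\operatorname{color}(Q)\leq i}\lambda_iQ,\qquad D_i=\bigcup_{\operatorname{color}(Q)<i}\lambda_iQ.\]
These sets are closed in $\Omega$, and $X_k=\Omega$.

\smallskip
\emph{Choice of $\delta$.} Let $Q$ have color $i\geq1$, and let $Q'$ range over its neighbors of smaller color. Denote by $D$ and $V$ the images of $\bigcup\lambda_iQ'$ and $\bigcup\Int\lambda_{i-1}Q'$ under $x\mapsto(x-c_Q)/\ell_Q$. Then $D\subset V$, and $(D,V)$ belongs to a finite set depending only on $n$.

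Put $\eps_k=1/(10L)$. Given $\eps_i$, choose $0<\eps_{i-1}\leq\eps_i/8$ so small that, for all these pairs $(D,V)$, Theorem \ref{EK} holds with
\[U=\Int6Q_0,\qquad Y=4Q_0,\qquad\eps=\eps_i/(8L),\]
and with $9L\eps_{i-1}$ in the role of $\delta$. Set $\delta=\eps_0$. These numbers do not depend on $\cF_0$.

We construct homeomorphisms $F_i\colon\Omega\to\Omega'$ with $F_i=F_{i-1}$ on $D_i$, and finite sets $\cF_i$ of smooth embeddings of $\lambda_iQ_0$ depending only on $n,L,\cF_0$, such that:
\begin{itemize}
\item[(a$_i$)] $|F_i-f|\leq\eps_i\ell_Q$ on each $Q\in\cW$,
\item[(b$_i$)] $(F_i)_Q|_{\lambda_iQ_0}\in\cF_i$ if $Q$ has color at most $i$,
\item[(c$_i$)] $F_i$ is unobstructed rel $X_i$.
\end{itemize}
For $i=0$ these are the hypotheses, and $F=F_k$, $\cF=\cF_k$ will prove the proposition. Suppose the construction has reached $i-1$.

\smallskip
\emph{Choice of models.} Partition $\mathcal B$ into finitely many sets of diameter at most $\eps_{i-1}$. Let $Q$ have color $i$ and write $G=(F_{i-1})_Q$. The \emph{type} of $Q$ consists of the pair $(D,V)$, the restriction of $G$ to $V\cap10Q_0$, and the member $\mathcal P$ of the partition which contains $f_Q$. By (b$_{i-1}$) and \eqref{transition}, the type lies in a finite set determined by $n$, $L$ and $\cF_{i-1}$.

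A \emph{model} for a type is an embedding $H\colon10Q_0\to\R^n$ which has the prescribed restriction to $V\cap10Q_0$ and lies within $2\eps_{i-1}$ of some member of $\mathcal P$. By (a$_{i-1}$) we have $|G-f_Q|\leq2\eps_{i-1}$, so $G$ is a model for the type of $Q$. For each type which has a model, fix one model $H$ once and for all. It is a smooth embedding near $D\cap W$, where $W=\Int4Q_0$. Fix also the set $\Theta$ which Lemma \ref{list} gives for $H|_W$, $X=D\cap W$ and $\eps=\eps_i/(8L)$. Let $\cF_i$ consist of the restrictions to $\lambda_iQ_0$ of the members of $\cF_{i-1}$ and of all the maps $H\circ\theta$ with $\theta\in\Theta$.

\smallskip
\emph{Passing to the model.} Let $Q$ and $G$ be as above, and let $H$ be the fixed model for the type of $Q$. Then $|H-G|\leq5\eps_{i-1}$, and
\begin{equation}\label{lower}
|G(y)-G(x)|\geq|y-x|/L-4\eps_{i-1}\qquad\text{for }x,y\in10Q_0.
\end{equation}
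For $x\in6Q_0$, invariance of domain and \eqref{lower} show that $G(B(x,1))$ contains the ball with center $G(x)$ and radius $1/L-4\eps_{i-1}>5\eps_{i-1}$. So $h=G^{-1}\circ H$ is an embedding of $\Int6Q_0$. It is the identity on $V\cap\Int6Q_0$, and $|h-\id|\leq9L\eps_{i-1}$ by \eqref{lower}. Theorem \ref{EK} gives a homeomorphism $\sigma$ with
\[G\circ\sigma=H\text{ on }4Q_0,\qquad|\sigma-\id|\leq\eps_i/(8L).\]
It is joined to the identity by an isotopy with compact support in $(\Int6Q_0)\setminus D$.

The cubes $10Q$ of color $i$ are disjoint and form a locally finite family. We may therefore make this change in all of them at once, obtaining a homeomorphism $\widetilde F\colon\Omega\to\Omega'$ with $\widetilde F_Q=G\circ\sigma$. By (c$_{i-1}$) and Remark \ref{isotopy}, $\widetilde F$ is unobstructed rel $D_i$.

\smallskip
\emph{Smoothing the model.} If $n\geq5$, take a concordance $\Gamma$ rel $D_i$ from $\Sigma_{\id}$ to $\Sigma_{\widetilde F}$. For each $Q$ of color $i$, restrict $\Gamma$ to $\Int4Q\times\R$, rescale, and choose $\theta\in\Theta$ by Lemma \ref{list}(3). If $n\leq3$, choose any $\theta\in\Theta$. Define $F_i$ by $(F_i)_Q=G\circ\sigma\circ\theta$ for these $Q$, and $F_i=F_{i-1}$ outside the corresponding cubes $6Q$.

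We have $F_i=F_{i-1}$ on $D_i$ and $(F_i)_Q=H\circ\theta$ on $W$, which gives (b$_i$). The map $F_i$ is a smooth embedding near $X_i$. For $n\geq5$, each concordance supplied by Lemma \ref{list}(3) differs from $\Gamma$ only over a compact subset of $\Int4Q$. Hence these concordances fit together with $\Gamma$, which gives (c$_i$). Finally,
\[|G\circ\sigma\circ\theta-f_Q|\leq2\eps_{i-1}+L|\sigma\circ\theta-\id|\leq2\eps_{i-1}+\eps_i/4\leq\eps_i/2.\]
Since $\ell_Q\leq2\ell_{Q'}$ for each neighbor $Q'$ of $Q$, we obtain (a$_i$).
\end{proof}

\subsection{Correcting the Volume away from a Compact Set}

\begin{lemma}\label{flux}
Let $f,v\colon\Omega\to\R^n$ be locally Lipschitz with $|Df|,|Dv|\leq M$. There is a vector field $\xi_0$ with $|\xi_0|\leq M^{n-1}|v-f|$ such that $\Div\xi_0=\det Dv-\det Df$ in the sense of distributions.
\end{lemma}

\begin{proof}
Put $f_t=f+t(v-f)$ and $\xi_0=\int_0^1(\adj Df_t)(v-f)\,dt$. For smooth maps, the Piola identity gives $\partial_t\det Df_t=\Div((\adj Df_t)(v-f))$. Integrate in $t$. The general case follows by mollification and dominated convergence.
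\end{proof}

\begin{proposition}\label{volume}
Let $f\colon\Omega\to\Omega'$ be locally $L$-bi-Lipschitz with $\det Df=1$ almost everywhere. Let $K\subset\Omega$ be compact, $G=\Omega\setminus K$ and $d=d_{G,r}$. Let $v\colon\Omega\to\Omega'$ be a $C^m$ diffeomorphism, smooth on $G$, with $\det Dv>0$. Assume:
\begin{enumerate}
\item $v$ is locally $M$-bi-Lipschitz, and $|v-f|\leq Md$ and $|D^2v|\leq M/d$ on $G$,
\item $\int_{B(a,t)}|v-f|=o(t^{n+m})$ as $t\to0$, uniformly for $a\in K$,
\item $|D^{m+1}v(x)|=o(1/d(x))$ as $\dist(x,K)\to0$ with $x\in G$.
\end{enumerate}
Then there is a $C^m$ diffeomorphism $g\colon\Omega\to\Omega'$ with $\det Dg=1$, such that $g=v$ and $Dg=Dv$ on $K$. Moreover $g$ is locally $C$-bi-Lipschitz and $|g-v|\leq Cd_{\Omega,r}$, where $C=C(n,L,M)$.
\end{proposition}

\begin{proof}
Put $u=\det Dv-1$. By Lemma \ref{flux}, $u=\Div\xi_0$ with $|\xi_0|\leq C|v-f|$.

For $a\in K$ and $\zeta\in C_c^\infty(B(0,1))$, hypothesis (2) gives
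\[\int u(a+ty)\zeta(y)\,dy=-t^{-1}\int\xi_0(a+ty)\cdot\nabla\zeta(y)\,dy=o(t^{m-1}).\]
Since $u\in C^{m-1}$ and $\zeta$ is arbitrary, the Taylor polynomial of $u$ of order $m-1$ vanishes at every $a\in K$. Consequently
\begin{equation}\label{uflat}
|D^ju|=o(d^{m-1-j})\quad\text{as }\dist(x,K)\to0,\qquad0\leq j\leq m.
\end{equation}
For $j<m$ this is Taylor's theorem. For $j=m$ it follows from (3), because $D^mu$ is affine in $D^{m+1}v$ with coefficients bounded near $K$. By (1) we also have $|u|+d|Du|\leq C$ throughout $G$.

\smallskip
\emph{A smooth field with divergence $u$.} Enumerate $\cW(G,r)$ as $Q_1,Q_2,\dots$, with sides $\ell_i$. Take a smooth partition of unity $\phi_i$ on $G$ with $\phi_i$ supported in $2Q_i$ and $|D^j\phi_i|\leq C_j\ell_i^{-j}$. Let $\beta_i\in C_c^\infty(\Int Q_i)$ be rescalings of one function, each with integral one. Define
\[a_{il}=\int\xi_0\cdot(\phi_l\nabla\phi_i-\phi_i\nabla\phi_l),\qquad u_i=u\phi_i+\frac12\sum_la_{il}(\beta_i+\beta_l).\]
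Since $a_{il}=-a_{li}$, we have $\sum_iu_i=u$ on $G$. Since
\[\sum_la_{il}=\int\xi_0\cdot\nabla\phi_i=-\int u\phi_i,\]
each $u_i$ has integral zero. Also $a_{il}=0$ unless $2Q_i$ meets $2Q_l$, so $u_i$ is smooth with support in $\Int10Q_i$. Finally,
\[|a_{il}|\leq C\ell_i^{-1}\int_{2Q_i}|v-f|.\]
Using \eqref{size}, (1), (2) and \eqref{uflat}, we conclude that
\begin{equation}\label{pieces}
|u_i|+\ell_i|Du_i|\leq C,\qquad\sum_{j=0}^m\ell_i^j\sup|D^ju_i|=o(\ell_i^{m-1})\quad\text{as }\dist(Q_i,K)\to0.
\end{equation}

On functions $p\in C_c^\infty((0,1)^n)$ with integral zero, the divergence has a linear right inverse which produces compactly supported fields and is bounded in every $C^j$ norm. To see this, fix $b\in C_c^\infty(0,1)$ with integral one, and put
\[p_0=p,\qquad p_l=b(x_1)\cdots b(x_l)\int p\,dx_1\cdots dx_l.\]
Then $p_n=0$, and we take the $l$-th component of the field to be the primitive of $p_{l-1}-p_l$ in $x_l$.

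Rescale this operator to $10Q_i$, apply it to $u_i$, and sum over $i$. We obtain a smooth field $\xi$ on $G$ with $\Div\xi=u$. By \eqref{pieces} and bounded overlap,
\begin{equation}\label{xi}
|\xi|/d+|D\xi|\leq C,\qquad|D^j\xi|=o(d^{m-j})\quad\text{as }\dist(x,K)\to0,\quad0\leq j\leq m.
\end{equation}

\smallskip
\emph{The flow.} For $0\leq t\leq1$ put $\rho_t=1+tu\geq M^{-n}$. Define $Z_t=-\xi/\rho_t$ on $G$ and $Z_t=0$ on $K$. By \eqref{uflat}, $|D^j(1/\rho_t)|=O(d^{-j})$ near $K$ for $j\leq m$. Together with $|Du|\leq C/d$, this shows that $Z_t$ also satisfies \eqref{xi}, uniformly in $t$. Hence $Z_t$ is $C^m$ on $\Omega$, and its derivatives of order at most $m$ vanish on $K$.

Since $|Z_t|\leq Cd_{\Omega,r}$, the function $d_{\Omega,r}$ changes by at most a bounded factor along each trajectory. The flow $\psi_t$ of $Z_t$ therefore exists for $0\leq t\leq1$ and consists of $C^m$ diffeomorphisms of $\Omega$. The trajectory of $x$ has length at most $Cd_{\Omega,r}(x)$. By Gronwall's inequality, $\psi_t$ is locally $C$-bi-Lipschitz. On $K$ we have $\psi_t=\id$ and $D\psi_t=I$.

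On $G$ we have $\partial_t\rho_t+\Div(\rho_tZ_t)=0$, so $(\rho_t\circ\psi_t)\det D\psi_t=1$. The same identity holds on $K$, where $u=0$. Thus $g=v\circ\psi_1$ has all the stated properties.
\end{proof}

\section{$C^m$ Lusin Approximation by Volume Preserving Diffeomorphisms}\label{secmain}

We can now prove the approximation theorem. Recall that its differentiability hypothesis always holds for $m=1$, and that smoothability always holds in the cases of Remark \ref{automatic}.

\begin{theorem}\label{main}
Let $n\neq4$ and $L\geq1$. There is $C=C(n,L)$ with the following property. Let $f\colon\Omega\to\Omega'$ be a smoothable locally $L$-bi-Lipschitz homeomorphism which is $m$ times $L^1$ differentiable almost everywhere, where $m\geq1$. Then for every $\eps>0$ there is a $C^m$ diffeomorphism $g\colon\Omega\to\Omega'$ such that:
\begin{enumerate}
\item $g=f$ and $Dg=Df$ on a compact set $K\subset\Omega$ with $|\Omega\setminus K|<\eps$,
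\item $g$ is locally $C$-bi-Lipschitz,
\item $|g(x)-f(x)|\leq\min\{\eps,C\dist(x,\partial\Omega)\}$ for all $x\in\Omega$,
\item $\det Dg=1$ everywhere, if $\det Df=1$ almost everywhere.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume $\eps<|\Omega|$. Let $\delta$ be given by Proposition \ref{smoothing}. Let $\eta$ be the reciprocal of a large integer, chosen below in terms of $n$, $L$ and $\delta$ only. Take $K_0$ and $w_0$ from Lemma \ref{jets} with $|\Omega\setminus K_0|<\eps/2$. Fix a power of two $N>20$ with
\[\big(1-(1-20/N)^n\big)|\Omega|<\eps/2.\]
The scale $r$ is a small power of two and is chosen last. Unless stated otherwise, $o(\cdot)$ refers to $r\to0$ with everything above fixed.

\smallskip
\emph{The compact set.} For a dyadic cube $R$ of side $Nr$, let $R[j]$ be the concentric cube of side $(N-2j)r$. Call $R$ \emph{good} if $R[10]$ meets $K_0$, and put
\[K=K_0\cap\bigcup_{R\text{ good}}R[10].\]
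For small $r$, every dyadic cube of side $Nr$ which meets $K_0$ lies in $\Omega$, and its dyadic subcubes of side $r$ belong to $\cW=\cW(\Omega,r)$. Hence $|\Omega\setminus K|<\eps$.

Let $w$ be given by Theorem \ref{Whitney} for $w_0$ and $K$. In each good cube choose $a_R\in K\cap R$, and put $A_R(x)=f(a_R)+Df(a_R)(x-a_R)$. This affine map is $L$-bi-Lipschitz. The function $\omega$ in Theorem \ref{Whitney} does not depend on $K$. So, uniformly on all good cubes,
\begin{equation}\label{good}
|f-A_R|+|w-A_R|=o(r),\qquad|Dw-DA_R|=o(1),
\end{equation}
and at points of good cubes outside $K$,
\begin{equation}\label{second}
\dist(x,K)\,|D^2w(x)|=o(1).
\end{equation}

\smallskip
\emph{The initial homeomorphism.} For small $r$, the map $f^{-1}\circ A_R$ is defined on $R$ and is within $o(r)$ of the identity. Rescale by $1/r$ and apply Theorem \ref{EK} with $U=\Int R$, $Y=R[1]$ and $D=V=\varnothing$. This is possible because $N$ is fixed. We obtain a homeomorphism $\theta_R$, joined to the identity by an isotopy with compact support in $\Int R$, such that
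\[f\circ\theta_R=A_R\text{ on }R[1],\qquad|f\circ\theta_R-f|=o(r).\]

The maps $A_R$ do not come from a finite list, so we round them. Fix $\phi\in C_c^\infty((-2,2)^n)$ such that $\sum_{z\in\Z^n}\phi(x-z)A(z)=A(x)$ for every affine $A$. A tensor product of hat functions, convolved with an even mollifier, has this property. Let $b_z$ be a point of $\eta r\Z^n$ nearest to $A_R(rz)$, and put
\[S_R(x)=\sum_{z\in\Z^n}\phi(x/r-z)\,b_z.\]
Then on $\R^n$,
\begin{equation}\label{round}
|D^j(S_R-A_R)|\leq C(n)\eta r^{1-j},\qquad j=0,1,2.
\end{equation}

Let $\chi$ be a smooth cutoff equal to $1$ on $R[3]$ and supported in $R[2]$, with $0\leq\chi\leq1$ and $|D\chi|\leq C(n)/r$. For small $\eta$, the map
\[\kappa_R=\id+\chi\,(DA_R)^{-1}(S_R-A_R)\]
satisfies $|D\kappa_R-I|\leq1/2$. It is therefore a diffeomorphism supported in $R[2]$, joined to the identity by the linear isotopy. Define $F_0=f\circ\theta_R\circ\kappa_R$ on each good $R$, and $F_0=f$ elsewhere. Then $F_0=S_R$ on $R[3]$.

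\smallskip
\emph{Verification of the hypotheses of Proposition \ref{smoothing}.} Let $\cW_0$ consist of the dyadic cubes of side $r$ contained in the cubes $R[5]$ with $R$ good. On good cubes we have $|F_0-f|\leq C(n)\eta r+o(r)$. This gives hypothesis (1), once $\eta$ and then $r$ are small.

For $Q\in\cW_0$, the restriction of $(F_0)_Q$ to $2Q_0$ is a combination of a fixed finite set of translates of $\phi$. Its coefficients $b_z/r-z_Q$ lie in $\eta\Z^n$ and are bounded by $C(n,L)$. Thus hypothesis (2) holds with a finite set $\cF_0$ depending only on $n$ and $L$.

The union of the cubes $2Q$ with $Q\in\cW_0$ is the union of the pairwise disjoint cubes $R[9/2]$. Hypothesis (3) follows from Lemma \ref{start}.

We obtain a smooth diffeomorphism $F\colon\Omega\to\Omega'$ which equals $S_R$ on each $R[5]$. Since $\cF$ is finite and depends only on $n$ and $L$, on every $Q\in\cW$ we have
\begin{equation}\label{Fbounds}
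|DF|+|(DF)^{-1}|+\ell_Q|D^2F|\leq C(n,L),\qquad|F-f|\leq\ell_Q.
\end{equation}

\smallskip
\emph{Inserting the Whitney extension.} Let $\chi'$ be a smooth cutoff equal to $1$ on $R[8]$ and supported in $R[6]$, with $|D^j\chi'|\leq C(n)r^{-j}$ for $j\leq2$. Put $v_R=S_R+\chi'(w-S_R)$. By \eqref{good} and \eqref{round}, if $\eta$ and then $r$ are small, both $Dv_R$ and $DS_R$ are within $1/(2L)$ of $DA_R$ on all of $\R^n$. Hence $v_R$ and $S_R$ are $2L$-bi-Lipschitz diffeomorphisms of $\R^n$. They agree outside $R[6]$, so they map $R[5]$ onto the same set.

Define $v=v_R$ on each $R[5]$ and $v=F$ elsewhere. Then $v\colon\Omega\to\Omega'$ is a locally $C(n,L)$-bi-Lipschitz $C^m$ diffeomorphism, smooth outside $K$. It equals $w$ within distance $r$ of $K$. By \eqref{size}, \eqref{good}, \eqref{round} and \eqref{Fbounds},
\begin{equation}\label{vclose}
|v-f|\leq C(n,L)\,d_{\Omega,r}.
\end{equation}
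So for small $r$, the map $v$ has properties (1)--(3) of the theorem.

Assume from now on that $\det Df=1$ almost everywhere. Then $f$ preserves orientation. So does $v$, which was obtained from $f$ by composing with homeomorphisms supported in cubes. Put $d=d_{\Omega\setminus K,r}$.

\smallskip
\emph{Verification of Proposition \ref{volume}(1).} Suppose $0<\dist(x,K)\leq r$. Then $d(x)=\dist(x,K)$ and $v=w$ near $x$. The maps $v$ and $f$ agree on $K$ and are $2L$-Lipschitz on $R[8]$, so $|v(x)-f(x)|\leq4Ld(x)$. By \eqref{second}, $|D^2v(x)|\leq1/d(x)$ for small $r$.

Suppose instead $\dist(x,K)>r$. Then $d(x)=d_{\Omega,r}(x)$, and \eqref{vclose} bounds $|v-f|$. The bound $|D^2v|\leq C/d$ follows from \eqref{good}--\eqref{round} in the cubes $R[5]$, and from \eqref{Fbounds} and \eqref{size} elsewhere. Thus (1) holds with $M=M(n,L)$.

\smallskip
\emph{Verification of Proposition \ref{volume}(2) and (3).} Now $r$ is fixed. For $a\in K$ and $t<r$, Theorem \ref{Whitney} and Lemma \ref{jets} give
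\[\int_{B(a,t)}|v-f|\leq\int_{B(a,t)}|w-w_0|+\int_{B(a,t)}|w_0-f|=o(t^{n+m})\]
uniformly as $t\to0$. This is (2). Condition (3) is the last estimate in Theorem \ref{Whitney}.

\smallskip
\emph{Conclusion.} Proposition \ref{volume} gives a $C^m$ diffeomorphism $g$ with properties (1), (2) and (4). By \eqref{vclose} it satisfies $|g-f|\leq C(n,L)d_{\Omega,r}$, which is (3) provided $r$ was chosen small enough.
\end{proof}

\begin{corollary}\label{BE}
Let $n\neq4$ and let $f\colon\Omega\to\Omega'$ be locally $L$-bi-Lipschitz with $\det Df=1$ almost everywhere. Then $f$ is smoothable if and only if there are smooth, locally $C(n,L)$-bi-Lipschitz diffeomorphisms $g_j\colon\Omega\to\Omega'$ with $\det Dg_j=1$, such that $g_j\to f$ uniformly and
\[\|g_j-f\|_{W^{1,p}(\Omega)}+\|g_j^{-1}-f^{-1}\|_{W^{1,p}(\Omega')}\to0\qquad\text{for all }1\leq p<\infty.\]
The $g_j$ can be chosen so that $g_j-f$ extends continuously by zero to $\partial\Omega$.
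\end{corollary}

\begin{proof}
If such maps exist then $f$ is smoothable by definition. Conversely, apply Theorem \ref{main} with $m=1$ and $\eps=1/j$, obtaining $g_j$ and $K_j$. The maps $g_j$ and $g_j^{-1}$ are bounded in $W^{1,\infty}$. They agree to first order with $f$ and $f^{-1}$ outside $\Omega\setminus K_j$ and $f(\Omega\setminus K_j)$ respectively, and both sets have measure less than $1/j$. This gives the convergence.

By \cite[Theorem 1]{Avi10}, each $g_j$ can be approximated in the Whitney $C^1$ topology by smooth volume preserving maps. In that topology diffeomorphisms form an open set and inversion is continuous. Replacing $g_j$ by a close enough approximation, and increasing the constant by one, completes the proof.
\end{proof}

\section{A Volume Preserving Map with no Controlled Approximation}\label{secexample}

We finish by showing that smoothability does not follow from the other hypotheses of Theorem \ref{main}.

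\begin{theorem}\label{example}
For every $n\geq9$ there are bounded domains $\Omega,\Omega'\subset\R^n$ and a bi-Lipschitz homeomorphism $f\colon\Omega\to\Omega'$ such that:
\begin{enumerate}
\item $\det Df=1$ almost everywhere, and $f$ is smooth outside a relatively closed null set,
\item $f$ is not smoothable,
\item if $p>n$, no sequence of $C^1$ embeddings $\Omega\to\R^n$ which is bounded in $W^{1,p}$ converges to $f$ in measure.
\end{enumerate}
\end{theorem}

\subsection{Construction of the Map}

Consider
\[B=\{z\in\mathbb C^5:|z|=1,\ z_1^2+z_2^2+z_3^2+z_4^3+z_5^5=0\}.\]
This is a homotopy $7$-sphere which is not diffeomorphic to $S^7$ \cite{Bri66}. The defining polynomial trivializes its normal bundle in $S^9$. Hence $B$ embeds in $\R^n$ with trivial normal bundle for every $n\geq9$.

By \cite{Sma62}, $B$ is obtained by gluing two discs along an orientation preserving diffeomorphism $\varphi$ of $S^6$. By \cite{Mos65}, after an isotopy we may assume that $\varphi$ preserves volume. Its suspension
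\[\Phi(\cos t,(\sin t)\,y)=(\cos t,(\sin t)\,\varphi(y))\]
is a volume preserving bi-Lipschitz homeomorphism of $S^7$, smooth away from the poles.

We may regard $B$ as the union of two charts, one a copy of $S^7$ without the south pole and the other a copy of $S^7$ without the north pole, with transition map $\Phi$. The round volume then defines a smooth volume form on $B$. Let $\iota\colon S^7\to B$ be the identity in the first chart and $\Phi$ in the second. It is bi-Lipschitz, preserves volume, and is smooth away from one point.

Choose a smooth tubular neighborhood $B\times\R^{n-7}\to\R^n$. Lebesgue measure pulls back to a smooth positive density $a(q,y)$ times the product volume. Replacing the last coordinate $y_{n-7}$ by the integral of $a$ in that variable, starting from $0$, makes the density equal to one. Thus, for a small ball $P\subset\R^{n-7}$ centered at $0$, there is a smooth volume preserving embedding $e_1$ of a neighborhood of $B\times\overline P$ into $\R^n$. Shrinking $P$, we obtain in the same way such an embedding $e_0$ for $S^7\times\overline P$. Define
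\[\Omega=e_0(S^7\times P),\qquad\Omega'=e_1(B\times P),\qquad f=e_1\circ(\iota\times\id)\circ e_0^{-1}.\]
This map is bi-Lipschitz. After composing $e_1$ with a reflection if necessary, it satisfies Theorem \ref{example}(1).

\subsection{Failure of Approximation}

Suppose $f$ is smoothable. Lemma \ref{start} with $X=\varnothing$ shows that $\Sigma_f$ is concordant to the standard structure of $\Omega$. Pulling back by $e_0$, the structure $(\iota^*B)\times P$ on $S^7\times P$ is concordant to the standard one. By Theorem \ref{KS}(4), $\iota^*B$ is concordant to the standard structure on $S^7$. Theorem \ref{KS}(1) with $Y=S^7$ then shows that $B$ is diffeomorphic to $S^7$. This contradiction proves (2).

A sequence as in (3) would converge to $f$ locally uniformly, by Morrey's inequality and the Arzel\`a--Ascoli theorem. On every open $U\Subset\Omega$, a $C^1$ embedding of $\Omega$ is a uniform limit of smooth embeddings. So $f$ would be smoothable, contradicting (2). This completes the proof of Theorem \ref{example}.

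\end{document}
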